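\documentclass[a4paper,11pt]{amsart}

\usepackage[a4paper]{geometry}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage{hyperref}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{nota}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\DeclareMathOperator{\Gal}{Gal}
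\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\title[On the Hilbert property for elliptic and abelian fibrations]{On the Hilbert property for families of elliptic curves and abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assuming the finiteness of Tate--Shafarevich groups, we prove the conjecture of Campana and Corvaja--Zannier for non-isotrivial elliptic surfaces over number fields which have a section and irreducible fibers. If the base has genus at most one, such a surface acquires the weak Hilbert property over a finite extension, whatever its geometric genus. The result extends to Weierstrass fibrations over projective space with squarefree discriminant, among them Calabi--Yau varieties of every dimension at least two, and to families of abelian varieties with irreducible monodromy and a fiber of odd toric rank.

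Under the same assumption, rational points are potentially dense on every non-isotrivial elliptic fibration with a section over a unirational or abelian variety. We use no conjecture on the factorisation of polynomial values. The main input is an unconditional theorem on the growth of the Selmer groups of the fibers in one fixed number field.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a number field $L$. A \emph{cover} of $X$ is a finite surjective morphism $f:Y\to X$ with $Y$ normal and integral. The variety $X$ has the \emph{Hilbert property} if
\[X(L)\setminus\bigcup_{i=1}^r f_i(Y_i(L))\]
is Zariski-dense for every finite family of covers $f_i:Y_i\to X$ of degree at least $2$. It has the \emph{weak Hilbert property} if this holds for every finite family of ramified covers. The first notion makes sense for open varieties as well, and it is a birational invariant. A variety over $\Qb$ has a property \emph{potentially} if one of its models over a number field has it.

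Campana \cite{Cam04} introduced the class of special varieties and predicted that their rational points are potentially dense. Together with a conjecture of Corvaja and Zannier \cite{CZ17}, this leads to the following statement (see \cite[Section 1]{CDJLZ22}).

\begin{conjecture}[Campana, Corvaja--Zannier]\label{conjCCZ}
A smooth projective special variety over $\Qb$ potentially has the weak Hilbert property.
\end{conjecture}

An elliptic surface with a section is special exactly when its base has genus $0$ or $1$. Its geometric genus can be arbitrarily large, and then it has Kodaira dimension one. We study Conjecture \ref{conjCCZ} for these surfaces and for their analogues in higher dimension.

\begin{nota}
An \emph{abelian fibration} is a morphism $\pi:X\to B$ of smooth projective varieties over $\Qb$, with $\dim B\geq1$, whose restriction to some dense open set $U\subset B$ is a principally polarised abelian scheme $\cA\to U$ of relative dimension $g\geq1$. In particular, $\pi$ has a rational section. When $g=1$ we speak of an \emph{elliptic fibration}. We then write $j\in\Qb(B)$ for its $j$-invariant, and call it \emph{non-isotrivial} if $j$ is not constant.
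\end{nota}

Our results on rational points depend on one standard conjecture, applied to the fibers of $\pi$.

\begin{conjecture}[Shafarevich--Tate]\label{conjSha}
The group $\Sha(A/L)$ is finite for every abelian variety $A$ over a number field $L$.
\end{conjecture}

\subsection{Main results}

Our main theorem is the following.

\begin{thm}\label{thmmain}
Let $\pi:X\to B$ be an abelian fibration, where $B$ is a rational variety or a curve of genus one. Suppose that
\begin{enumerate}
\item\label{hypmono} for every prime $\ell$ and every connected finite \'etale cover $B'\to B$, the local system $\cA[\ell]$ is irreducible on $U\times_BB'$;
\item\label{hyptoric} for some $b_0\in U(\Qb)$, the semistable reduction of $\cA_{b_0}$ at some finite place of $\Qb$ has odd toric rank.
\end{enumerate}
Assume Conjecture \ref{conjSha}. Then $X$ potentially has the weak Hilbert property. If $B$ is rational, then $X$ potentially has the Hilbert property.
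\end{thm}

For an elliptic fibration, hypothesis (\ref{hyptoric}) says that $j$ takes a value which is not an algebraic integer, so it holds whenever $j$ is not constant. If moreover $B$ is rational, hypothesis (\ref{hypmono}) says that the generic fiber has no isogeny of prime degree. When there are such isogenies, the conclusion still holds for some member of the isogeny class.

\begin{thm}\label{thmisog}
Let $X\to B$ be a non-isotrivial elliptic fibration over a rational variety. Assume Conjecture \ref{conjSha}. Then there is an elliptic fibration $X'\to B$, with generic fiber isogenous to that of $X$, such that $X'$ potentially has the Hilbert property.
\end{thm}

For density alone, no condition on the monodromy is needed and more bases are allowed.

\begin{thm}\label{thmdense}
Let $X\to B$ be an elliptic fibration. Suppose that one of the following holds.
\begin{enumerate}
\item\label{densea} There is a dominant rational map from an abelian variety to $B$ (for instance, $B$ is unirational), and $j$ is not a constant algebraic integer.
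\item\label{denseb} $B=\PP^m$, and $\cA\to U\subset\PP^m$ is defined over a number field with a real place.
\end{enumerate}
Assume Conjecture \ref{conjSha}. Then the rational points of $X$ are potentially dense.
\end{thm}

Thus Conjecture \ref{conjSha} implies potential density for every elliptic surface with a section over $\PP^1_\Q$. The next corollary gives concrete cases of Theorem \ref{thmmain}.

\begin{coro}\label{corex}
Assume Conjecture \ref{conjSha}.
\begin{enumerate}
\item\label{exa} Let $X$ be a non-isotrivial elliptic surface over $\Qb$ with a section and irreducible fibers. Then $X$ potentially has the weak Hilbert property if and only if its base has genus at most one.
\item\label{exb} Let $m,d\geq1$, and let $f_4,f_6\in\Qb[t_0,\dots,t_m]$ be forms of degrees $4d$ and $6d$ such that $4f_4^3+27f_6^2$ is squarefree. Then the elliptic fibration over $\PP^m$ given by
\[y^2=x^3+f_4(t)x+f_6(t)\]
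potentially has the Hilbert property.
\end{enumerate}
\end{coro}

In part (\ref{exb}), the case $m=1$ gives surfaces of geometric genus $d-1$. For arbitrary $m$, the general member is a Calabi--Yau variety when $d=m+1$, and has Kodaira dimension $m$ when $d>m+1$.

\begin{rem}
All these results are conditional. The proofs of Theorems \ref{thmmain} and \ref{thmisog} construct one number field $L$ and one prime $p$, and use only the finiteness of the groups $\Sha(\cA_b/L)[p^\infty]$. The underlying statement about Selmer groups, Theorem \ref{thmgrowth}, is unconditional. We prove nothing about genus one fibrations without a section.
\end{rem}

\subsection{Previous results}

Bogomolov and Tschinkel \cite{BT00} proved potential density for elliptic K3 surfaces by constructing rational multisections. Gong \cite{Gon26} recently treated hyperk\"ahler varieties with a Lagrangian fibration. By a theorem of Ulmer \cite{Ulm17}, a very general complex elliptic surface over $\PP^1$ with a section and geometric genus at least $2$ has no rational multisection other than the zero section.

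Corvaja and Zannier \cite{CZ17} proved the Hilbert property for the Fermat quartic surface. Their method was extended by Demeio \cite{Dem21} and by Gvirtz-Chen and Mezzedimi \cite{GCM23,GCM24} to many K3 surfaces and to Enriques surfaces. It is unconditional, but it requires two elliptic fibrations, and a surface of Kodaira dimension one has only one. Conjecture \ref{conjCCZ} for abelian varieties is proved in \cite{CDJLZ22}. We know of no earlier result, even a conditional one, on the Hilbert property of a general elliptic surface of large geometric genus.

The parity of the rank has often been used to obtain density over $\Q$; see \cite{Roh93}, \cite{Man95}, \cite{GM98}, \cite{Hel03}, \cite{VA11} and \cite{Des19}. For non-isotrivial surfaces over $\PP^1_\Q$, the theorems of Helfgott \cite{Hel03} and Desjardins \cite{Des19} assume the parity conjecture. They also need either restrictions on the factors of the discriminant, or Chowla's conjecture and the squarefree conjecture. Theorem \ref{thmdense} removes these extra assumptions at the cost of a finite extension of the ground field. Parity is applied to points of bounded degree on products of curves in \cite{BFG25}.

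Our proof combines the following ingredients. T.~and V.~Dokchitser \cite{DD10,DD09a} and Mazur and Rubin \cite{MR07} showed that certain sums of Selmer ranks in a dihedral extension are determined modulo $2$ by the ramified primes. In a family, this makes the uncontrolled bad primes of the fibers irrelevant. As in \cite{CZ17} and \cite{Dem21}, we restrict the covers to a fiber, where the \'etale ones cut out cosets in the Mordell--Weil group. The difficulty is that these cosets could fill the group. We choose the extension $L$ in such a way that its Galois group distinguishes the new points from all these cosets at once. For this we use fields cut out by Galois representations of bounded dimension, whose smallness was exploited for another purpose in \cite{BFW16}.

\subsection{Outline of the paper}

Section \ref{sectools} recalls three results on rational points and constructs a normal subgroup $\cN$ of the absolute Galois group. Section \ref{secgrowth} shows that $\cN$ acts non-trivially on the Selmer groups of many fibers over a fixed field. Section \ref{seccovers} describes the points of a fiber which can lift to a given cover. Theorems \ref{thmmain}, \ref{thmisog} and \ref{thmdense} are proved in Section \ref{secproof}, and Corollary \ref{corex} in Section \ref{secex}. The appendix contains a lemma on finite groups.

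\section{Rational points and Galois groups}\label{sectools}

Number fields are taken inside $\Qb$. We write $G_k$ for the absolute Galois group of a field $k$, and $\overline U$ for the base change to $\Qb$ of a variety $U$ over a number field. Cohomology is \'etale or Galois cohomology.

\subsection{Three results on rational points}

A set of rational points is \emph{thin} if it lies in the union of a proper closed subset and of the images of the rational points of finitely many covers of degree at least $2$. The first result combines \cite[Proposition 3.2.1 and Theorem 3.5.3]{Ser08} with weak approximation.

\begin{thm}\label{thmthin}
Let $L/K$ be an extension of number fields, $\Theta\subset\PP^m(L)$ a thin set, and $\Sigma$ a finite set of places of $K$. Then $\PP^m(K)\setminus\Theta$ is dense in $\prod_{v\in\Sigma}\PP^m(K_v)$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{CDJLZ22}}]\label{thmCDJLZ}
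Let $A$ be an abelian variety over a number field $L$, and let $\Omega\subset A(L)$ be a Zariski-dense subgroup. Given finitely many ramified covers of $A$, there is a coset in $\Omega$ of a subgroup of finite index, no point of which lifts to an $L$-point of any of them.
\end{thm}

The third result is a case of the Darmon--Granville extension of Faltings' theorem.

\begin{thm}[\cite{Dar97}]\label{thmDG}
Let $B$ be a curve of genus one over a number field $L$, and let $b_1\in B(L)$ and $\ell\geq2$. Fix a finite set $S$ of primes containing those of bad reduction. Only finitely many $b\in B(L)\setminus\{b_1\}$ have intersection number with $b_1$ divisible by $\ell$ at every prime outside $S$.
\end{thm}

\subsection{A normal subgroup of the Galois group}

Let $U$ be a dense open subset of $B$, where $B$ is $\PP^m$ or an elliptic curve over a number field $K$. If $B$ is an elliptic curve, put $U_n=[n]^{-1}(U)$ for $n\geq1$, and pull sheaves back from $U$ to $U_n$ by $[n]$. If $B=\PP^m$, we only allow $n=1$, and $U_1=U$.

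\begin{propo}\label{propN}
Let $g\geq1$. There is a closed normal subgroup $\cN\neq1$ of $G_K$ which acts trivially on $H^1(\overline U_n,T)$ for every $n$, every prime $\ell$, and every locally constant sheaf $T$ of $\F_\ell$-vector spaces on $U$ of rank at most $2g$.
\end{propo}

\begin{proof}
Suppose that $\pi_1(\overline U)$ is topologically generated by $c\geq1$ elements, and put $d=2gc$. A cocycle is determined by its values on generators. Hence $\dim H^1(\overline U,T')\leq d$ for every local system $T'$ of rank at most $2g$ with coefficients in a finite field.

Let $e$ be the integer attached to $d$ in Lemma \ref{lmgroups}. Call a finite group \emph{small} if the alternating group $\mathfrak A_e$ is not a quotient of one of its subgroups. Let $\cN$ be the intersection of the open normal subgroups of $G_K$ with small quotient. Small groups are stable under subgroups, quotients and extensions. So if $\cN$ were trivial, compactness would show that every finite quotient of $G_K$ is small. This is false, because the symmetric group $\mathfrak S_e$ is a Galois group over $K$.

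It remains to show that the image of $G_K$ in the automorphism group of $H^1(\overline U_n,T)$ is small. For $n=1$ it lies in $\GL_d(\F_\ell)$, and Lemma \ref{lmgroups} applies. In general,
\[H^1(\overline U_n,T)=H^1(\overline U,T\otimes[n]_*\F_\ell).\]
Over $K_n=K(B[n])$, the cover $[n]$ is Galois with abelian group. So for a large enough finite extension $\F$ of $\F_\ell$, the sheaf $[n]_*\F$ on $B_{K_n}$ is a successive extension of sheaves of rank one. It follows that $H^1(\overline U_n,T)\otimes\F$ has a $G_{K_n}$-stable filtration whose quotients have dimension at most $d$. The image of $G_{K_n}$ is then an extension of a subgroup of a power of $\GL_d(\F)$ by an $\ell$-group, and it is small. Since $\Gal(K_n/K)\subset\GL_2(\Z/n\Z)$ is small, so is the image of $G_K$.
\end{proof}

\section{Growth of the rank in a fixed extension}\label{secgrowth}

\subsection{A formula for the parity of the rank}

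Let $A$ be an abelian variety over a number field $K$, and let $F/K$ be a finite extension. We write $\cX_p(A/F)$ for the Pontryagin dual of the $p^\infty$-Selmer group, tensored with $\Q_p$. If $L/F$ is Galois, then $\cX_p(A/F)=\cX_p(A/L)^{\Gal(L/F)}$. If $\Sha(A/L)[p^\infty]$ is finite, then
\begin{equation}\label{eqsha}
\cX_p(A/L)=\Hom(A(L),\Q_p).
\end{equation}

Fix a non-zero invariant form $\omega$ of top degree on $A$, defined over $K$. For a prime $w$ of $F$, let $c_w$ be the Tamagawa number and let $\omega_w^o$ be a N\'eron form. Put
\[C_w=c_w\,|\omega/\omega_w^o|_w,\qquad C(A/F)=\prod_wC_w.\]

\begin{thm}[{\cite[Section 4.5]{DD10}, see also \cite[Section 1.4]{DD09a}}]\label{thmDD}
Let $p$ be an odd prime and let $F/K$ be a dihedral extension of degree $2p$, with quadratic subfield $M$. Let $\rho$ be an irreducible two-dimensional representation of $\Gal(F/K)$ over $\Qb_p$. For every principally polarised abelian variety $A$ over $K$,
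\[\dim\cX_p(A/M)+\langle\rho,\cX_p(A/F)\rangle\equiv\ord_p\frac{C(A/F)}{C(A/M)}\pmod2,\]
where the bracket denotes the multiplicity of $\rho$.
\end{thm}

\subsection{The local terms}

Write the right hand side as $\sum_ve_v$, where $e_v$ collects the contributions of the primes of $F$ and of $M$ above the prime $v$ of $K$.

\begin{lm}\label{lmlocal}
Keep the notation of Theorem \ref{thmDD}.
\begin{enumerate}
\item\label{loca} If the decomposition group of $v$ in $F/K$ is cyclic, then $e_v$ is even.
\item\label{locb} If $v\nmid p$ and $A$ has good reduction at $v$, then $e_v=0$.
\item\label{locc} Suppose that $v\nmid p$ is inert in $M$ and ramifies in $F/M$. If $A$ has split semistable reduction of toric rank $r$ at $v$, then $e_v=r$.
\end{enumerate}
\end{lm}

\begin{proof}
(\ref{loca}) If the decomposition group has order $1$ or $p$, then both $F$ and $M$ have an even number of primes above $v$. In each field these primes are conjugate and have the same $C_w$, so both products are squares. If the group has order $2$, then $M$ has one prime $w$ above $v$, and $w$ splits completely in $F$. The quotient is $C_w^{p-1}$.

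(\ref{locb}) When $v\nmid p$, the absolute values are $p$-adic units. Here all the $c_w$ equal $1$.

(\ref{locc}) Each of the two fields has one prime above $v$. The component group is constant, and is the cokernel of the monodromy pairing between two lattices of rank $r$. A finite extension multiplies this pairing by the ramification index \cite[IX, Sections 10 and 11]{SGA7}. The quotient of the Tamagawa numbers is therefore $p^r$.
\end{proof}

\begin{lm}\label{lmKisin}
Let $\cA\to U$ be an abelian scheme, where $U$ is a variety over a non-archimedean local field $K_v$ of characteristic zero. The set of $b\in U(K_v)$ such that $\cA_b$ has split semistable reduction of toric rank $r$ is open.
\end{lm}

\begin{proof}
Let $\ell$ be a prime not divisible by $v$, let $V=V_\ell(\cA_b)$, and let $I$ be the inertia group. The condition means that $I$ acts unipotently on $V$ and that $V/V^I$ is a trivial $G_{K_v}$-module of dimension $r$ \cite[IX]{SGA7}. By Kisin's theorem \cite{Kis99}, the isomorphism class of the $G_{K_v}$-module $V_\ell(\cA_b)$ is a locally constant function of $b$.
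\end{proof}

The case $r=0$ of this lemma is the case of good reduction.

\subsection{Construction of the extension}

\begin{thm}\label{thmgrowth}
Let $U$ be a smooth variety over a number field $K$, and let $\cA\to U$ be a principally polarised abelian scheme. Let $b_0\in U(K)$ satisfy hypothesis (\ref{hyptoric}) of Theorem \ref{thmmain}, and let $\cN\neq1$ be a closed normal subgroup of $G_K$. For infinitely many odd primes $p$ there exist
\begin{itemize}
\item a finite Galois extension $L/K$,
\item a $p$-subgroup $N$ of the image of $\cN$ in $\Gal(L/K)$,
\item a finite set $\Sigma$ of primes of $K$, and open neighborhoods $W_v\subset U(K_v)$ of $b_0$ for $v\in\Sigma$,
\end{itemize}
such that $N$ acts non-trivially on $\cX_p(\cA_b/L)$ for every $b\in U(K)$ lying in all the $W_v$.
\end{thm}

\begin{proof}
\emph{The quadratic extension.} Choose $\tau\in\cN$ with $\tau\neq1$. Choose a finite Galois extension $K_1/K$ on which $\tau$ is non-trivial, with a prime $\fq_1$ at which $\cA_{b_0}$ has split semistable reduction of odd toric rank $r$. Let $Q$ be the norm of $\fq_1$.

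For $a\geq1$, the integer $Q^{2^a}+1$ exceeds $2$ and is not divisible by $4$. Let $p$ be one of its odd prime factors. The order of $Q$ modulo $p$ is $2^{a+1}$, so $p$ tends to infinity with $a$. Put $M=K_1(\mu_p)$. The $2^a$-th power of the Frobenius of $\fq_1$ in $\Gal(M/K_1)$ is an involution which inverts $\mu_p$. Let $K'$ be its fixed field and let $\fq$ be a prime of $K'$ above $\fq_1$. Then $\fq\nmid p$, and $\fq$ is inert in $M$.

\emph{Two dihedral extensions.} Let $S$ be the set of primes of $K'$ which divide $p$ or at which $\cA_{b_0}$ has bad reduction. It contains $\fq$. Let $\fr_0$ be a prime of $K$ which splits completely in $M$ and lies below no prime of $S$, and let $\fr$ be a prime of $K'$ above it. By weak approximation, there are $u_1,u_2\in K'^\times$ such that
\begin{enumerate}[(a)]
\item $u_1$ is a uniformiser at $\fq$, and a local $p$-th power at the other primes of $S$;
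\item $u_2$ is a local $p$-th power at all the primes of $S$;
\item $u_1$ and $u_2$ are uniformisers at $\fr$, and units at the other primes above $\fr_0$.
\end{enumerate}
The fields $F_i=M(u_i^{1/p})$ are dihedral of degree $2p$ over $K'$. Let $L$ be the Galois closure of $F_1F_2$ over $K$. Since $M/K$ is Galois, $\Gal(L/M)$ is a $p$-group, normal in $\Gal(L/K)$. Let $N$ be its intersection with the image of $\cN$.

We claim that $N$ maps onto $\Gal(F_i/M)$ for $i=1,2$. Let $\mathfrak R$ be a prime of $L$ above $\fr$. Its inertia group lies in $\Gal(L/M)$ and is tame, hence cyclic. By (c), a generator $\gamma$ of this group restricts to a generator of $\Gal(F_i/M)$. The primes $\mathfrak R$ and $\tau\mathfrak R$ have different restrictions to $K_1$, because $\fr_0$ splits completely in $K_1$. So $\tau\mathfrak R$ does not lie above $\fr$. By (c) again, its inertia group, which is generated by $\tau\gamma\tau^{-1}$, acts trivially on $F_i$. The commutator $\gamma\tau\gamma^{-1}\tau^{-1}$ lies in $N$ and acts on $F_i$ as $\gamma$ does. This proves the claim.

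\emph{The neighborhoods.} Let $S'$ be the finite set of primes of $K'$ outside $S$ at which $u_1$ or $u_2$ is not a unit. Let $\Sigma$ be the set of primes of $K$ below $S'\cup\{\fq\}$. By Lemma \ref{lmKisin}, we can choose the $W_v$ so that, for every $b$ as in the statement, $A=\cA_b$ has good reduction at the primes of $S'$ and split semistable reduction of toric rank $r$ at $\fq$.

We apply Lemma \ref{lmlocal} to $A$ and $F_i/K'$. A prime outside $S\cup S'$ is unramified in $F_i$, so its contribution is even, whatever the reduction of $A$. The primes of $S'$ contribute $0$. At a prime where $u_i$ is a local $p$-th power, the decomposition group has order at most $2$, and the contribution is even. The only remaining case is the prime $\fq$ for $i=1$, which contributes $r$. Therefore
\[\ord_p\frac{C(A/F_1)}{C(A/M)}\ \text{ is odd},\qquad \ord_p\frac{C(A/F_2)}{C(A/M)}\ \text{ is even}.\]

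Suppose that $N$ acts trivially on $\cX_p(A/L)$. By the claim, $\Gal(F_i/M)$ acts trivially on $\cX_p(A/F_i)$, so no irreducible two-dimensional representation of $\Gal(F_i/K')$ occurs in this space. Theorem \ref{thmDD} then says that $\dim\cX_p(A/M)$ is both odd and even, a contradiction.
\end{proof}

\section{The different types of covers}\label{seccovers}

\subsection{Notation and definitions}\label{secnota}

Let $U$ be a smooth geometrically integral variety over a number field $K$. We consider principally polarised abelian schemes $\cA_1,\dots,\cA_s$ over $U$ and a set $\Psi$ of isogenies between them, in one of the two following situations.
\begin{enumerate}[(I)]
\item We have $s=1$, and $\cA_1[\ell]$ is irreducible on $\overline U$ for every prime $\ell$. The set $\Psi$ consists of the multiplications $[\ell]$ by primes.
\item The set $U$ is open in $\PP^m$, and the generic fibers of the $\cA_i$ represent the isogeny class over $\Qb(U)$ of an elliptic curve with non-constant $j$-invariant. The set $\Psi$ consists of the multiplications $[\ell]$ by primes and of all the isogenies of prime degree over $\Qb(U)$ with target one of the $\cA_i$, taken up to isomorphism of the source.
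\end{enumerate}

In situation (II) the geometric monodromy group is open in $\SL_2(\widehat\Z)$, so it stabilises only finitely many cyclic subgroups. Hence the isogeny class is finite, and so is the number of isogenies of prime degree. After enlarging $K$ and shrinking $U$, we assume that these isogenies are defined over $U$, and that each of their kernels which is constant on $\overline U$ is constant on $U$.

Fix a finite Galois extension $L/K$ and put $k=L(U)$. In both situations, an isogeny over $k$ onto the generic fiber of $\cA_i$, whose kernel $T$ is a simple $G_k$-module, is isomorphic to a member of $\Psi$. Such a kernel is killed by a prime $\ell$. Moreover,
\begin{equation}\label{eqH0}
H^0(\overline U,T)=0,\quad\text{or else we are in situation (II) and }T=\Z/\ell\Z.
\end{equation}
Indeed, in situation (II) every geometrically stable line in $\cA_i[\ell]$ is defined over $K(U)$.

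For $\psi:\cA_h\to\cA_i$ in $\Psi$ with kernel $T$, and $b\in U(L)$, let
\[\delta_\psi:\cA_{i,b}(L)\longrightarrow H^1(L,T_b)\]
be the Kummer map. Its kernel is $\psi(\cA_{h,b}(L))$.

\subsection{Covers which are \'etale on the generic fiber}

\begin{lm}\label{lmetale}
Let $f:Y\to\cA_{i,L}$ be a cover of degree at least $2$. Suppose that the generic fiber of $Y\to U_L$ is geometrically integral and is \'etale over the generic fiber $A$ of $\cA_{i,L}$. Then there are $\psi\in\Psi$, with target $\cA_i$ and simple kernel $T$, and a class $\alpha\in H^1(k,T)$ such that
\[f(Y_b(L))\subset\{P\in\cA_{i,b}(L)\ :\ \delta_\psi(P)=\alpha(b)\}\]
for all $b\in U(L)$ in a dense open subset of $U_L$.
\end{lm}

\begin{proof}
The origin of $A$ gives $\pi_1(A)=\widehat T\rtimes G_k$, where $\widehat T$ is the full Tate module. The generic fiber of $Y$ corresponds to a proper open subgroup $H$ which maps onto $G_k$. So $H\cap\widehat T$ is a proper open $G_k$-submodule of $\widehat T$. Let $H'$ be a maximal proper submodule containing it. The subgroup $H'\rtimes G_k$ defines an isogeny $\psi$ with simple kernel $T=\widehat T/H'$.

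The image of $H$ in $T\rtimes G_k$ is a complement to $T$, and so defines a class $\alpha\in H^1(k,T)$. The cover corresponding to $HH'$ is the twist of $\psi$ by $\alpha$, and the generic fiber of $Y$ maps to it. This factorisation spreads out over a dense open subset of $U_L$. Finally, a point $P$ lifts to the twist of $\psi$ by $\alpha(b)$ exactly when $\delta_\psi(P)=\alpha(b)$.
\end{proof}

We call $\alpha$ \emph{unramified} if it lies in the subgroup $H^1(U_L,T)$ of $H^1(k,T)$, and \emph{ramified} otherwise.

\subsection{The case of a ramified class}

\begin{lm}\label{lmram}
Suppose that $\alpha$ is ramified.
\begin{enumerate}
\item\label{rama} For infinitely many primes $v$ of $K$, there is a non-empty open set $W_v\subset U(K_v)$ such that, for $b\in U(K)\cap W_v$, the class $\alpha(b)$ is defined and is not in the image of $\delta_\psi$.
\item\label{ramb} If $U$ is open in a curve of genus one, then $\alpha(b)$ is in the image of $\delta_\psi$ for only finitely many $b\in U(L)$.
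\end{enumerate}
\end{lm}

\begin{proof}
By purity of the branch locus, the $T$-torsor defined by $\alpha$ is ramified along a prime divisor $D$ of $U_L$. The inertia group of $D$ is procyclic and acts trivially on $T$. It therefore acts on the torsor through a group of translations of order $\ell$, and all its orbits have $\ell$ elements.

Let $R$ be the normalisation of $U_L$ in the torsor. Every prime divisor of $R$ above $D$ has ramification index $\ell$. On a small enough affine open set $V$ meeting $D$, we thus have the following. The divisor $D\cap V$ is smooth, with an equation $\varphi=0$. The scheme $R$ is the torsor of $\alpha$ over $V\setminus D$. Finally,
\[\varphi=\varepsilon z^\ell,\qquad\text{with }z\in\cO(R_V)\text{ and }\varepsilon\in\cO(R_V)^\times.\]
Spread out these data, together with the abelian schemes and the \'etale isogeny $\psi$, over a smooth model $\mathcal V$ of $V$ away from a finite set $S$ of primes of $L$.

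Let $w\notin S$, and let $b\in V(L)\cap\mathcal V(\cO_w)$ satisfy $\varphi(b)\neq0$. Suppose that $\alpha(b)=\delta_\psi(P)$. The torsor $R_b\simeq\psi^{-1}(P)$ then has a point over an unramified extension of $L_w$. This point is integral, because $R_V$ spreads out to a finite $\mathcal V$-scheme. The equation $\varphi=\varepsilon z^\ell$ gives
\begin{equation}\label{eqdiv}
w(\varphi(b))\equiv0\pmod\ell.
\end{equation}

Now choose a point $b_1\in(D\cap V)(L')$, where $L'$ contains $L$ and is finite and Galois over $K$.

For (\ref{rama}), take a large prime $v$ which splits completely in $L'$, and a prime $w$ of $L$ above it. Then $L_w=K_v$. The set $W_v$ of $b\in\mathcal V(\cO_w)$ with $w(\varphi(b))=1$ is open. It is non-empty, since $\varphi$ is part of a system of \'etale coordinates at the reduction of $b_1$. Its points violate (\ref{eqdiv}).

For (\ref{ramb}), let $w'$ be a prime of $L'$ outside a suitable finite set. If $b$ meets $b_1$ modulo $w'$, then $b$ is an integral point of $\mathcal V$ at $w'$, and the intersection number is $w'(\varphi(b))$. By (\ref{eqdiv}) it is divisible by $\ell$. We conclude with Theorem \ref{thmDG}.
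\end{proof}

\subsection{The case of an unramified class}

\begin{lm}\label{lmunram}
Suppose that $\alpha$ is unramified. Let $\sigma\in\Gal(L/K)$ be the image of an element of $G_K$ which acts trivially on $H^1(\overline U,T)$. Then
\[\xi_\sigma=\sigma\alpha-\alpha\]
belongs to the subgroup $H^1(L,H^0(\overline U,T))$ of $H^1(U_L,T)$. If $b\in U(K)$ and $\delta_\psi(P)=\alpha(b)$, then $\delta_\psi(\sigma P-P)=\xi_\sigma$.
\end{lm}

\begin{proof}
The sheaf $T$ is defined on $U$, so $G_K$ acts on the terms of the inflation-restriction sequence
\[0\to H^1(L,H^0(\overline U,T))\to H^1(U_L,T)\to H^1(\overline U,T),\]
and the maps are equivariant. This gives the first assertion. Since $b$ is rational over $K$, both $\delta_\psi$ and evaluation at $b$ commute with $\Gal(L/K)$. This gives the second.
\end{proof}

By (\ref{eqH0}), the class $\xi_\sigma$ vanishes unless we are in situation (II) and $T=\Z/\ell\Z$. The next two lemmas deal with that case.

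\begin{lm}\label{lmpole}
Let $C$ be a smooth projective curve over $\Qb$. Let $E'\to E$ be an isogeny of prime degree $\ell$ over $\Qb(C)$, with $j(E)$ non-constant. Then at some pole of $j(E)$, the function $j(E')$ has a pole of $\ell$ times higher order.
\end{lm}

\begin{proof}
The isogeny defines a surjective morphism $C\to X_0(\ell)$. The two $j$-invariants are the pull-backs of functions on $X_0(\ell)$ with polar divisors $(0)+\ell(\infty)$ and $\ell(0)+(\infty)$. Take a point above the appropriate cusp.
\end{proof}

\begin{lm}\label{lmconst}
In situation (II), let $\psi:\cA_h\to\cA_i$ have kernel $\Z/\ell\Z$. If $K$ contains a certain number field depending only on $\psi$, the following holds. For every prime $v$ of $K$, there is a non-empty open set $W_v\subset U(K_v)$ such that $\psi:\cA_{h,b}(F)\to\cA_{i,b}(F)$ is surjective for every $b\in W_v$ and every finite extension $F/K_v$.
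\end{lm}

\begin{proof}
Choose a line meeting $U$ on which $j$ is not constant. Let $t$ be a coordinate on it which vanishes at a pole given by Lemma \ref{lmpole}. For the restriction of $\cA_h$ to the line, write $-c_4/c_6=\beta t^a(1+O(t))$ with $\beta\neq0$. We require that the line, the coordinate $t$ and $\sqrt\beta$ be defined over $K$.

Let $b$ be the point $t=z^2$, with $z\in K_v^\times$ small. Then $-c_4/c_6$ is a non-zero square at $b$, and
\[|j(\cA_{h,b})|_v>|j(\cA_{i,b})|_v>1.\]
These conditions define a non-empty open set $W_v\subset U(K_v)$.

For $b\in W_v$, the curve $\cA_{h,b}$ is a Tate curve $\mathbb G_m/q^\Z$ over $K_v$ \cite[Theorem V.5.3]{Sil94}. The kernel of $\psi$ is not $\mu_\ell$, because the quotient by $\mu_\ell$ has a larger $|j|_v$. It is therefore generated by some $q_1\in K_v^\times$ with $q_1^\ell=q$. On $F$-points, $\psi$ is the projection $F^\times/q^\Z\to F^\times/q_1^\Z$.
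\end{proof}

\subsection{A point which avoids all the cosets}

\begin{propo}\label{propfiber}
Let $b\in U(K)$ and put $\Gamma_i=\cA_{i,b}(L)$. Suppose that the $\cA_{i,b}$ are simple over $L$. Let $N\subset\Gal(L/K)$ be a $p$-group acting non-trivially on $\Gamma_1\otimes\Q$, where $p$ is an odd prime which is not the degree of a member of $\Psi$. Then there is an index $i$ with the following property.

Given finitely many ramified covers of $\cA_{i,b}$ over $L$, and finitely many isogenies $\psi:\cA_h\to\cA_i$ in $\Psi$, there is a Zariski-dense set of points $P\in\Gamma_i$ such that
\begin{enumerate}
\item\label{fiba} $P$ lifts to an $L$-point of none of the covers;
\item\label{fibb} for each of the isogenies, the class of $P$ in $\Gamma_i/\psi\Gamma_h$ is not fixed by $N$.
\end{enumerate}
\end{propo}

\begin{proof}
Let $\Lambda_i\subset\Gamma_i\otimes\R$ be the image of $\Gamma_i$ under the projector
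\[1-\frac1{|N|}\sum_{\sigma\in N}\sigma.\]
It is a discrete $N$-stable subgroup without non-zero invariant vector, and $\Lambda_1\neq0$. We use the Euclidean norm given by the N\'eron--Tate height of the principal polarisation. It is $N$-invariant. The map $[\ell]$ multiplies norms by $\ell$, and an isogeny of degree $\ell$ between elliptic curves multiplies them by $\sqrt\ell$.

Among the non-zero vectors of $\Lambda_1,\dots,\Lambda_s$, choose a shortest one, say $\lambda\in\Lambda_i$. Let $P_0\in\Gamma_i$ map to $\lambda$. We show that $P_0$ satisfies (\ref{fibb}) for every $\psi:\cA_h\to\cA_i$ in $\Psi$. Suppose not, and let $\ell$ be the prime which kills the kernel of $\psi$. Then
\[\sigma\lambda-\lambda\in\psi\Lambda_h\qquad\text{for all }\sigma\in N.\]

If $\ell\neq p$, summing over $\sigma$ gives $|N|\lambda\in\psi\Lambda_h$. We also have $\ell\lambda\in\psi\Lambda_h$, since $[\ell]$ factors through $\psi$. So $\lambda=\psi\mu$ for some $\mu\in\Lambda_h$. This $\mu$ is non-zero and shorter than $\lambda$, which is impossible.

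If $\ell=p$, then $\psi=[p]$. So $\sigma\lambda-\lambda=p\mu$ with $\mu\in\Lambda_i$ and $\|\mu\|\leq2\|\lambda\|/p<\|\lambda\|$. Hence $\mu=0$. As this holds for every $\sigma$, the vector $\lambda$ is invariant, which is also impossible.

Let $\nu$ be the product of the degrees of the given isogenies. Every point of $P_0+\nu\Gamma_i$ satisfies (\ref{fibb}). The group $\nu\Gamma_i$ is infinite, hence Zariski-dense in the simple abelian variety $\cA_{i,b}$. We apply Theorem \ref{thmCDJLZ} to this group and to the given covers, composed with the translation by $-P_0$. This gives a coset of finite index inside $P_0+\nu\Gamma_i$ on which (\ref{fiba}) holds, and such a coset is Zariski-dense.
\end{proof}

\section{Proof of Theorems \ref{thmmain}, \ref{thmisog} and \ref{thmdense}}\label{secproof}

For a rational base, we prove Theorems \ref{thmmain} and \ref{thmisog} together. A base of genus one has \'etale covers and does not satisfy weak approximation, so we treat it separately.

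\subsection{The case of a rational base}\label{secrational}

The Hilbert property is birational, so we may assume that $U$ is open in $\PP^m$. Put $\cA_1=\cA$. We are in situation (I) for Theorem \ref{thmmain}, and in situation (II) for Theorem \ref{thmisog}.

Let $b_0\in U(\Qb)$ satisfy hypothesis (\ref{hyptoric}). In situation (II), any point with non-integral $j$-invariant will do. In situation (I), Lemma \ref{lmKisin} shows that such points are Zariski-dense, so that shrinking $U$ does no harm. Choose a number field $K$ over which all the data and $b_0$ are defined, large enough for Section \ref{secnota} and Lemma \ref{lmconst}.

Let $\cN$ be given by Proposition \ref{propN}. Let $p$, $L$, $N$, $\Sigma$ and the $W_v$ be given by Theorem \ref{thmgrowth} for $\cA_1$, $b_0$ and $\cN$. We take $p$ different from the degrees of the members of $\Psi$. We show that one of the varieties $\cA_{i,L}$ has the Hilbert property, which proves both statements.

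Suppose the contrary. Then for each $i$ there are a proper closed subset $Z_i\subset\cA_{i,L}$ and a finite family $\mathscr F_i$ of covers of degree at least $2$, such that every point of $\cA_i(L)$ lies in $Z_i$ or lifts to an $L$-point of a member of $\mathscr F_i$. We divide these covers $Y$ into four types according to the generic fiber $Y_\eta$ of $Y\to U_L$. For each of them we impose a condition on a point $b\in U(K)$.

\medskip
\textbf{Type 1}: $Y_\eta$ is not geometrically integral. Since $Y$ is normal, the map $Y\to U_L$ factors through a cover of $U_L$ of degree at least $2$. Outside a thin subset of $\PP^m(L)$ we have $Y_b(L)=\emptyset$.

\textbf{Type 2}: $Y_\eta$ is geometrically integral, and is ramified over the generic fiber of $\cA_{i,L}$. For $b$ in a dense open set, $Y_b$ is normal and geometrically integral, and is a ramified cover of $\cA_{i,b}$.

\textbf{Type 3}: $Y$ is as in Lemma \ref{lmetale}, and the class $\alpha$ is ramified. We require $b$ to lie in an open set $W_v$ given by Lemma \ref{lmram}(\ref{rama}). Then $Y_b(L)=\emptyset$.

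\textbf{Type 4}: $Y$ is as in Lemma \ref{lmetale}, and the class $\alpha$ is unramified. By the choice of $\cN$, Lemma \ref{lmunram} applies to every $\sigma\in N$. If all the $\xi_\sigma$ vanish, then every $P$ in the image of $Y_b(L)$ has an $N$-invariant class modulo $\psi(\cA_{h,b}(L))$.

If some $\xi_\sigma$ is non-zero, it is a non-trivial character $G_L\to\Z/\ell\Z$. By Chebotarev's theorem it is locally non-trivial at infinitely many primes $w$ of $L$. Choose one, and require $b$ to lie in the set $W_v$ of Lemma \ref{lmconst}, for the prime $v$ below $w$. Every class in the image of $\delta_\psi$ is then trivial at $w$. So the equation $\delta_\psi(\sigma P-P)=\xi_\sigma$ has no solution, and $Y_b(L)=\emptyset$.

\medskip
We choose the primes $v$ used for types 3 and 4 distinct and outside $\Sigma$. We also require that $b\in W_v$ for $v\in\Sigma$, that $b$ lie in the open sets of Lemma \ref{lmetale}, and that $\cA_{i,b}\not\subset Z_i$ for all $i$. In situation (I), we further require that $\cA_b[2]$ be a simple $G_L$-module. By Hilbert's irreducibility theorem this holds outside a thin set, and it implies that $\cA_b$ is simple over $L$.

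Altogether, we have excluded a thin subset of $\PP^m(L)$ and imposed non-empty open conditions at finitely many distinct primes of $K$. By Theorem \ref{thmthin}, some $b\in U(K)$ satisfies all the conditions.

By Theorem \ref{thmgrowth}, the group $N$ acts non-trivially on $\cX_p(\cA_b/L)$. By Conjecture \ref{conjSha} and (\ref{eqsha}), it acts non-trivially on $\cA_b(L)\otimes\Q$. Let $i$ be the index given by Proposition \ref{propfiber}. We apply that proposition to the fibers over $b$ of the covers of type 2 in $\mathscr F_i$, and to the isogenies attached to the covers of type 4. We obtain a point of $\cA_{i,b}(L)$ outside $Z_i$ which lifts to no member of $\mathscr F_i$. This is a contradiction. \qed

\subsection{The case of a base of genus one}

Take $b_0$ as the origin of $B$. Choose a number field $K$ over which $X$, $\pi$, $\cA$ and $b_0$ are defined, and such that $B(K)$ is infinite. Let $\cN$ be given by Proposition \ref{propN}, and let $p$, $L$, $N$, $\Sigma$ and the $W_v$ be given by Theorem \ref{thmgrowth}. We show that $X_L$ has the weak Hilbert property.

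Let $Z\subset X_L$ be a proper closed subset, and consider finitely many ramified covers $Y\to X_L$. We must find a point of $X(L)\setminus Z$ which lifts to none of them. We may assume that each $Y$ is geometrically integral, since otherwise it has no $L$-point.

Let $Y\to B_Y\to B_L$ be the Stein factorisation. The generic fiber of $Y\to B_Y$ is geometrically integral. If $B_Y$ has genus at least $2$, then by Faltings' theorem the image of $Y(L)$ lies in finitely many fibers of $\pi$. We add these fibers to $Z$ and discard $Y$. For the remaining covers, $B_Y\to B_L$ is \'etale. As $Y\to X_L$ is ramified, the map $Y\to X\times_BB_Y$ has degree at least $2$.

Let $n$ be a common multiple of the degrees of the maps $B_Y\to B_L$, and let $\cA'\to U_n$ be the pull-back of $\cA$ by $[n]$. The pull-back of $B_Y$ by $[n]$ is geometrically a disjoint union of copies of $B$. So each of its components which has an $L$-point maps isomorphically to $B_L$. Above such a component, the pull-back of $Y$ restricts to a cover of $\cA'_L$ of degree at least $2$ with geometrically integral generic fiber. Let $\mathscr F$ be the finite family of these covers, and let $Z'$ be the preimage of $Z$ in $\cA'_L$. It suffices to find a point of $\cA'(L)\setminus Z'$ which lifts to no member of $\mathscr F$.

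By hypothesis (\ref{hypmono}), the scheme $\cA'\to U_n$ is in situation (I). The members of $\mathscr F$ have type 2, 3 or 4 in the sense of Section \ref{secrational}.

The groups $B(K_v)$ are profinite. Hence the set of $x\in B(K)$ such that $nx\in W_v$ for all $v\in\Sigma$ contains a subgroup of finite index, and it is infinite. All but finitely many of these $x$ have the following properties.
\begin{enumerate}[(a)]
\item The fiber $\cA'_x$ is not contained in $Z'$, the point $x$ lies in the open sets of Lemma \ref{lmetale}, and the covers of type 2 restrict to ramified covers of $\cA'_x$.
\item The covers of type 3 have no $L$-point above $x$. This is Lemma \ref{lmram}(\ref{ramb}).
\item The fiber $\cA'_x=\cA_{nx}$ is simple over $L$.
\end{enumerate}
To see (c), consider the finite \'etale $U$-scheme which parametrises the non-zero proper subgroups of $\cA[2]$. By hypothesis (\ref{hypmono}), the smooth compactification of each of its geometric components is ramified over $B$, so it has genus at least $2$. By Faltings' theorem this scheme has finitely many $L$-points. A non-zero proper abelian subvariety of $\cA_{nx}$ over $L$ would give one above $nx$.

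Fix such an $x$. By Proposition \ref{propN}, the group $\cN$ acts trivially on $H^1(\overline U_n,\cA'[\ell])$ for all $\ell$. So Lemma \ref{lmunram} applies, and the classes $\xi_\sigma$ vanish by (\ref{eqH0}). A point of $\cA'_x(L)$ which lifts to a cover of type 4 therefore has an $N$-invariant class modulo $\ell\cA'_x(L)$, where $\ell$ is the prime attached to that cover.

On the other hand, $N$ acts non-trivially on $\cA'_x(L)\otimes\Q$, by Theorem \ref{thmgrowth} and Conjecture \ref{conjSha}. Proposition \ref{propfiber} gives the required point. \qed

\subsection{Density}

\begin{proof}[Proof of Theorem \ref{thmdense}]
In case (\ref{densea}), we may pull back the fibration and assume that $B$ is an abelian variety. Take as its origin a point $b_0\in U(\Qb)$ with non-integral $j$-invariant. By \cite{FJ74}, we can choose the field of definition $K$ so that $B(K)$ is Zariski-dense. Apply Theorem \ref{thmgrowth} with $\cN=G_K$. The points $b\in B(K)$ lying in all the $W_v$ include a subgroup of finite index, so they are Zariski-dense in $B$. By (\ref{eqsha}), $\cA_b(L)$ is infinite for each of them. Hence $X(L)$ is Zariski-dense.

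In case (\ref{denseb}), we may now assume that $j$ is a constant algebraic integer. Then every fiber has potentially good reduction everywhere. Let $K$ be the given field, and fix $b_0\in U(K)$. Let $S$ consist of the primes dividing $6$ and the bad primes of $\cA_{b_0}$. Choose $u\in K^\times$ which is negative at exactly one real place and is a local square at the primes of $S$, and put $M=K(\sqrt u)$. By weak approximation and Lemma \ref{lmKisin}, there is a Zariski-dense set of $b\in U(K)$ such that $\cA_b$ has good reduction at the primes ramified in $M$.

We compute the root number of such a fiber over $M$, grouping the local factors according to the places of $K$. A split place gives two equal factors, and a ramified prime gives $+1$. Above an inert prime, the residue field has characteristic at least $5$ and square order, so it contains the $24$th roots of unity. The local root number is then $+1$ by Rohrlich's formulae \cite[Theorem 3.1 and Remark 3.2]{DD10}. (Roots of unity are used in a similar way at additive places in \cite[Section 4]{Des19}.) Finally, the real place which becomes complex gives $-1$. The root number is therefore $-1$.

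Conjecture \ref{conjSha} implies the parity conjecture for elliptic curves over number fields \cite{DD11}. So $\cA_b(M)$ is infinite, and $X(M)$ is Zariski-dense.
\end{proof}

\begin{rem}
Parity gives no information on some of the remaining isotrivial surfaces. Suppose that $\sqrt{-1}\in K$, that $4$ divides $[K:\Q]$, and that $y^2=x^3+a_4x+a_6$ has good reduction everywhere over $K$. Then all its quadratic twists over all finite extensions of $K$ have root number $+1$ (compare \cite{DD09b}). We do not know whether the surfaces $f(t)y^2=x^3+a_4x+a_6$ always have potentially dense rational points.
\end{rem}

\section{Families of arbitrarily large geometric genus}\label{secex}

\begin{proof}[Proof of Corollary \ref{corex}]
In both parts $j$ will be non-constant, so hypothesis (\ref{hyptoric}) holds. We check hypothesis (\ref{hypmono}). By Lemma \ref{lmpole}, an elliptic curve over the function field of a projective curve has no isogeny of prime degree if its $j$-invariant is non-constant and has only simple poles. Its $\ell$-torsion is then irreducible for every $\ell$.

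In part (\ref{exa}), the singular fibers have Kodaira type $I_1$ or $II$. So the poles of $j$ are simple, and they remain simple after an \'etale base change. Theorem \ref{thmmain} thus applies when the base has genus at most one. When it has genus at least two, the rational points are not potentially dense, by Faltings' theorem.

In part (\ref{exb}), put $\Delta=4f_4^3+27f_6^2$. An irreducible common factor of $f_4$ and $\Delta$ would divide $f_6$, and its square would divide $\Delta$. So $f_4$ and $\Delta$ are coprime, and $j=6912f_4^3/\Delta$ has reduced polar divisor of degree $12d$. Its restriction to a general line has $12d$ poles, all simple. Hence $\cA[\ell]$ is irreducible over this line, and therefore over $U$. Since $\PP^m$ is simply connected, Theorem \ref{thmmain} applies.
\end{proof}

\begin{rem}
There are also examples with fibers of large dimension. Take a Lefschetz pencil of plane curves of degree at least $3$ over $\Qb$. Let $B$ be a curve of genus at most one, and let $B\to\PP^1$ be any finite morphism which is unramified above the singular members. Let $\cA$ be the pull-back to $B$ of the family of Jacobians.

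On every connected \'etale cover of $B$, the monodromy group is that of the pencil, because $\PP^1$ is simply connected. This group is generated by the transvections in the vanishing cycles. These cycles span the first homology of a fiber, and form one orbit up to sign. A non-zero invariant subspace of $\cA[\ell]$ pairs non-trivially with some vanishing cycle. It therefore contains that cycle, and hence all of them. This gives hypothesis (\ref{hypmono}).

A singular member is irreducible with one node. A smooth member congruent to it modulo a large prime has a Jacobian of toric rank one at that prime. This gives hypothesis (\ref{hyptoric}).
\end{rem}

\appendix

\section{Properties of small groups}

\begin{lm}\label{lmgroups}
Let $d\geq2$, let $q_1<q_2$ be primes greater than $d$, and put $e=q_2^2$. Call a finite group small if $\mathfrak A_e$ is not a quotient of one of its subgroups.
\begin{enumerate}[(a)]
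\item Subgroups, quotients and extensions of small groups are small. Solvable groups are small.
\item For every prime $\ell$, every finite subgroup of $\GL_d(\overline\F_\ell)$ is small.
\item The group $\GL_2(\Z/n\Z)$ is small for every $n\geq1$.
\end{enumerate}
\end{lm}

\begin{proof}
(a) Only the case of extensions needs an argument. Let $G_0$ be normal in $G$, and let a subgroup $H\subset G$ map onto the simple group $\mathfrak A_e$. The image of $H\cap G_0$ is either $\mathfrak A_e$ or trivial. In the first case $G_0$ is not small, and in the second $G/G_0$ is not small.

(b) Choose $q\in\{q_1,q_2\}$ different from $\ell$. A representation of a finite $q$-group over $\overline\F_\ell$ is semisimple, and the dimensions of its irreducible constituents are powers of $q$. As $d<q$, every finite $q$-subgroup of $\GL_d(\overline\F_\ell)$ is abelian. Having abelian Sylow $q$-subgroups passes to subgroups and quotients. But $\mathfrak A_e$ contains the non-abelian $q$-group $(\Z/q\Z)\wr(\Z/q\Z)$, because $q$ is odd and $e\geq q^2$.

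(c) This group is an extension of $\prod_{\ell\mid n}\GL_2(\F_\ell)$ by a solvable group.
\end{proof}

\end{document}
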